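\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\J}{\mathbb J}
\newcommand{\eps}{\varepsilon}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tY}{\widetilde Y}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Zeros of infinite order for subelliptic equations]
{Zeros of infinite order for a class\\ of subelliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35H20, 35B60, 35R03, 35B65}

\begin{abstract}
We construct a nonzero harmonic function on a Carnot group of step three
which vanishes to infinite order at a point. This answers a question of
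Garofalo and Rotz in the negative. By means of Gevrey estimates we also show
that, on every Carnot group, such a zero has a positive and finite exponential
order. The finiteness extends to all sums of squares of analytic H\"ormander
vector fields, and gives a pointwise form of Bony's uniqueness theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper is concerned with the zeros of the solutions of $Lu=0$, where
\begin{equation}\label{L}
L=\sum_{j=1}^qX_j^2+\sum_{j=1}^qc_j(x)X_j+c_0(x),\qquad x\in\Omega\subset\R^d .
\end{equation}
Here $\Omega$ is open and connected, the vector fields $X_j$ and the functions
$c_j$ are real and analytic, and the $X_j$ together with their iterated brackets
span $\R^d$ at every point. All solutions are smooth by H\"ormander's theorem
\cite{H1}.

The model case is that of a Carnot group $\G$ of step $k$, that is, a simply
connected Lie group whose Lie algebra has a stratification
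$V_1\oplus\dots\oplus V_k$. A basis $X_1,\dots,X_q$ of $V_1$, viewed as
left-invariant vector fields, defines the sub-Laplacian $\Delta_\G=\sum X_j^2$.
The solutions of $\Delta_\G u=0$ are called harmonic. We write $\delta_r$ for
the dilations, $|p|$ for the Carnot--Carath\'eodory distance from $p$ to the
identity $0$, $B_r=\{|p|<r\}$ and $B(p,r)=pB_r$.

Bony \cite{Bo} proved that a solution of $Lu=0$ which vanishes on a nonempty
open set vanishes identically. Bahouri \cite{Ba} showed that this may fail when
$c_0$ is only smooth. Even with analytic coefficients the solutions need not be
analytic \cite{BG}; in general they only belong to a Gevrey class \cite{DZ}.
So Bony's theorem leaves open whether a solution is determined by its Taylor
series at one point.

Garofalo and Lanconelli \cite{GL} studied this problem on the Heisenberg group
with a frequency function of Almgren type. Garofalo and Rotz \cite{GR} extended
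the frequency to all Carnot groups, and singled out the case of harmonic
functions as the basic open question. They obtained a positive answer on
M\'etivier groups, where harmonic functions are analytic. In arbitrary step they
needed an additional hypothesis on the solution, a bound on its so-called
discrepancy. The later results of Banerjee \cite{Ban} and of Arya and Kumar
\cite{AK} rest on a hypothesis of the same kind. The question is raised again in
\cite[Section 4]{Ga}, along with that of the local boundedness of the frequency.

A smooth function is \emph{flat} at a point if all its derivatives, including
that of order zero, vanish there. An operator has the \emph{strong unique
continuation property} if the only solution on a connected open set which is
flat at some point is zero. Let $\J$ be $\R\times\R^3\times\R^3\times\R^3$ with
the group law
\[
(x,y,z,t)(x',y',z',t')=(x+x',\ y+y',\ z+z'+xy',\ t+t'+2xz'+x^2y').
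\]
This is the Carnot group of $2$-jets of curves in $\R^3$. It has step three, its
dilations are $\delta_r(x,y,z,t)=(rx,ry,r^2z,r^3t)$, and
\begin{equation}\label{LJ}
\Delta_\J=\partial_x^2+\sum_{j=1}^3
\big(\partial_{y_j}+x\,\partial_{z_j}+x^2\partial_{t_j}\big)^2 .
\end{equation}
Our first result is that strong unique continuation fails for this operator.

\begin{thm}\label{th1}
For every $0<a<3$ there is a real function $u\in C^\infty(\J)$,
$u\not\equiv0$, such that $\Delta_\J u=0$ on $\J$, $u$ is flat at $0$, and
\[
\sup_{B_r}|u|\le C\exp(-r^{-a}),\qquad 0<r\le1 .
\]
\end{thm}

A bounded frequency implies the doubling property and excludes flatness
(see \cite{GR,Ga}). Hence the frequency of $u$ is unbounded, and both questions
have a negative answer in step three. Pulling $u$ back gives the same
conclusion on every product $\J\times\G$, and on every free Carnot group with at
least four generators and step at least three.

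We next describe what remains of strong unique continuation on an arbitrary
group, with no hypothesis on the discrepancy.

\begin{thm}\label{th2}
Let $\G$ be a Carnot group of step $k\ge2$ and put
$a_k=(\frac12+\frac13+\dots+\frac1k)^{-1}$. There are positive constants
$A,C,c$, depending only on $\Delta_\G$, such that the following holds for every
$u$ harmonic in $B_4$ with $|u|\le1$, and for all $0<r\le1$.

{\rm(i)} If $\sup_{B_1}|u|\ge e^{-N}$ with $N\ge1$, then
$\sup_{B_r}|u|\ge\exp(-CN^kr^{-A})$.

{\rm(ii)} If $u$ is flat at $0$, then $\sup_{B_r}|u|\le C\exp(-c\,r^{-a_k})$.
\end{thm}

The lower bound does not need a group structure.

\begin{thm}\label{th3}
Let $L$ be as in \eqref{L} and let $p\in\Omega$. There is $A=A(L,p)$ such that
every solution $u\not\equiv0$ of $Lu=0$ in $\Omega$ satisfies
\[
\sup_{|x-p|<r}|u(x)|\ge\exp(-r^{-A})\qquad\text{for all sufficiently small }r>0 .
\]
\end{thm}

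\begin{rmk}
Theorem \ref{th1} shows that the lower bounds above cannot be replaced by powers
of $r$, and that $A\ge3$ in Theorem \ref{th2} when $\G=\J$. The power $N^k$ is
optimal on $\J$, see Remark \ref{sharp}. For fixed $r$, part (i) is a local
counterpart of the tunneling estimate for eigenfunctions of Laurent and
L\'eautaud \cite{LL2}; the new point is the dependence on $r$. We do not claim
that $a_k$ or $A$ is optimal. Theorem \ref{th1} says nothing about step two, or
about smaller groups of step three such as the Engel group.
\end{rmk}

The method for Theorem \ref{th2} comes from the work of Chen, Li and Xu
\cite{CLX} on kinetic equations, which in turn follows Durand \cite{Du}. One
applies a subelliptic estimate $N$ times, on nested domains separated by
$\rho/N$, and obtains Gevrey bounds. We run this scheme once for each layer of
the group, with $\rho$ depending on $N$. The Gevrey bounds also allow $u$ to
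serve as its own test function in a dual quantity, which we propagate from one
scale to the next by Holmgren's argument. The quantitative use of that argument
goes back to John \cite{Jo}, and the idea of propagating only low frequencies is
taken from Laurent and L\'eautaud \cite{LL1}.

Theorem \ref{th1} exploits the room left by Gevrey regularity. As in \cite{BG},
we superpose separated solutions, and as in Stieltjes' classical example we do
so against a measure with vanishing moments. The new ingredient is an average
over $O(3)$, which leaves a moment problem in two variables with few enough
conditions to be solved.

Section \ref{s2} contains the Gevrey estimates and the proof of Theorem
\ref{th2}(ii). The lower bounds are proved in Section \ref{s3}. In Section
\ref{s4} we solve the moment problem, and in Section \ref{s5} we prove Theorem
\ref{th1}.

\section{Subelliptic estimates and Gevrey bounds}\label{s2}

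In this section $C$ depends only on $\Delta_\G$, and $\G$ is identified with
$\R^d$ by exponential coordinates. Fix a basis $Z_1,\dots,Z_d$ of the Lie algebra
with $Z_i\in V_{w_i}$; we call $w_i$ the weight of $Z_i$. An element $Y$ of the
Lie algebra acts as a left-invariant field, and $\tY$ denotes the right-invariant
field $\tY v(p)=\frac{d}{ds}v(\exp(sY)p)|_{s=0}$. Right-invariant fields commute
with $\Delta_\G$, so they preserve harmonicity. Expanding
$\mathrm{Ad}_pZ_i$ in the basis gives
\begin{equation}\label{Ad}
\tZ_i=Z_i-\sum_{w_j>w_i}P_{ij}(p)\tZ_j,\qquad |P_{ij}(p)|\le C|p|^{w_j-w_i},
\end{equation}
with homogeneous polynomials $P_{ij}$.

H\"ormander's subelliptic estimate \cite{H1} implies that, for $V'\Subset V$
and $v$ harmonic in $V$,
\begin{equation}\label{sub}
\|v\|_{C^1(V')}\le C_{V',V}\|v\|_{L^2(V)} .
\end{equation}
After a translation and a dilation we get, for $v$ harmonic in $B(p,\eta)$,
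\begin{equation}\label{one}
|Z_iv(p)|\le C\eta^{-w_i}\sup_{B(p,\eta)}|v| .
\end{equation}

For a word $I=(i_1,\dots,i_m)$ we write $\tZ^I=\tZ_{i_1}\cdots\tZ_{i_m}$. We call
$I$ \emph{ordered} if $w_{i_1}\le\dots\le w_{i_m}$. For $1\le w\le k$ set
\[
\theta_w=\sum_{w<j\le k}\frac1j,\qquad s_w=w(1+\theta_w).
\]
Thus $\theta_1=1/a_k$. From $\theta_w-\theta_j\ge(j-w)/j$ for $w\le j$ we obtain
\begin{equation}\label{exp}
s_j-(j-w)\theta_w\le s_w\quad(w\le j),\qquad
s_i+s_j-s_{i+j}\ge\frac{2ij}{i+j}\ge1\quad(i+j\le k).
\end{equation}

\begin{prp}\label{gev}
Let $u$ be harmonic in $B_4$ with $|u|\le1$, and let $N\ge1$ be an integer. Then
\begin{equation}\label{iso}
\sup_{B_2}|\partial^\alpha u|\le C^NN^{k|\alpha|},\qquad|\alpha|\le N .
\end{equation}
Moreover, with $R_w=2^{w-k}N^{-\theta_w}$, every ordered word $I$ of length
$m\le N$ satisfies
\begin{equation}\label{aniso}
\sup_{B_{R_1}}|\tZ^Iu|\le\prod_{l=1}^m\big(CN^{s_{w_{i_l}}}\big).
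\end{equation}
\end{prp}

\begin{proof}
{\bf Step 1.} By \eqref{Ad} and \eqref{one},
$|\tZ_iv(p)|\le C\eta^{-k}\sup_{B(p,\eta)}|v|$ for $p\in B_3$, $\eta\le1$ and $v$
harmonic in $B(p,\eta)$. Apply this with $\eta=1/N$ on the balls $B_{3-l/N}$. It
gives $|\tZ^Iu|\le(CN^k)^m$ on $B_2$ for all words of length $m\le N$.

Let $p\in B_2$. The Taylor polynomial of degree $N$ of $Y\mapsto u(\exp(Y)p)$ is
$\sum_{j\le N}\tY^ju(p)/j!$, so it is bounded by $\exp(CN^k|Y|)$ for complex $Y$.
In coordinates, $p+\xi=\exp(Y(p,\xi))p$ with $Y$ polynomial and $Y(p,0)=0$.
Substituting, we get a polynomial in $\xi$ which has the same derivatives of
order $\le N$ at $0$ as $u(p+\xi)$, and which is bounded by $e^{CN}$ on the
polydisc of radius $N^{1-k}$. Cauchy's inequalities give \eqref{iso}.

\smallskip
{\bf Step 2.} Put $\Lambda_w=K_wN^{s_w}$, where $K_1\ge\dots\ge K_k\ge1$ are to
be chosen, and let $\Lambda^I$ be the product of the $\Lambda_{w_i}$ over the
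letters of $I$. By \eqref{exp},
\begin{equation}\label{Lam}
N\Lambda_{i+j}\le\Lambda_i\Lambda_j\qquad(i+j\le k).
\end{equation}
For $1\le w\le k$ and $0\le l\le N$ we prove the following statement.

\smallskip
\noindent$(H)_{w,l}$: \emph{if $I$ is ordered, has length at most $N$, has no
letter of weight less than $w$ and at most $l$ letters of weight $w$, then
$|\tZ^Iu|\le\Lambda^I$ on $B_{(2-l/N)R_w}$.}
\smallskip

The statement $(H)_{k,0}$ says that $|u|\le1$ on $B_2$. Also $(H)_{w+1,N}$
implies $(H)_{w,0}$, because $2R_w\le R_{w+1}$. So it suffices to pass from
$(H)_{w,l}$ to $(H)_{w,l+1}$. Let $I$ be as in $(H)_{w,l}$, of length less than
$N$, and put $v=\tZ^Iu$.

Let $w_j>w$. In $\tZ_j\tZ^I$ move the first letter to the right until the word is
ordered, and do the same with each commutator that appears. A commutation
replaces two letters by a bounded linear combination of letters whose weight is
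the sum of the two weights. A term can therefore involve only $n<k$ commutations,
and there are at most $(CN)^n$ such terms. The statement $(H)_{w,l}$ applies to
each of them. By \eqref{Lam} we get
$|\tZ_jv|\le C\Lambda_{w_j}\Lambda^I$ on $B_{(2-l/N)R_w}$, with $C$ independent of
$K_1,\dots,K_k$.

Now let $w_i=w$. We use \eqref{Ad}, then \eqref{one} with $\eta=R_w/N$, and then
\eqref{exp}. On $B_{(2-(l+1)/N)R_w}$ this gives
\[
|\tZ_iv|\le C\Big\{(N/R_w)^w+\sum_{w<j\le k}R_w^{j-w}\Lambda_j\Big\}\Lambda^I
\le C\Big(1+\sum_{j>w}K_j\Big)N^{s_w}\Lambda^I .
\]
Choosing $K_k,K_{k-1},\dots,K_1$ successively large, we obtain $(H)_{w,l+1}$.
Finally $(H)_{1,N}$ gives \eqref{aniso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(ii)]
Let $n\ge1$, $N=kn$ and $|p|\le\eps N^{-\theta_1}$, with $\eps$ small. Write
$p=\exp(Y_k)\cdots\exp(Y_1)$, where $Y_w\in V_w$ and $|Y_w|\le C|p|^w$. Apply
Taylor's formula with remainder of order $n$ along $\tY_k$, then to each
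polynomial term along $\tY_{k-1}$, and so on down to $\tY_1$. The final
polynomial terms are derivatives of $u$ at $0$, so they vanish. All intermediate
points lie in $B_{C|p|}\subset B_{R_1}$. Hence
\[
|u(p)|\le\sum_{w=1}^k\ \sum_{j_{w+1},\dots,j_k<n}
\frac{\sup_{B_{R_1}}\big|\tY_w^{\,n}\,\tY_{w+1}^{\,j_{w+1}}\cdots\tY_k^{\,j_k}u\big|}
{n!\,j_{w+1}!\cdots j_k!}.
\]
Only ordered words of length at most $N$ occur. The first inequality in
\eqref{exp} gives $s_w-w\theta_1\le1$. So, by \eqref{aniso}, each factor $\tY_w$
contributes at most $C|p|^wN^{s_w}\le C\eps n$. It follows that
\[
|u(p)|\le k\,e^{kC\eps n}(C\eps n)^n/n!\le ke^{-n}
\]
if $\eps$ is small enough. For $p\in B_r$ take the largest $n$ with
$r\le\eps(kn)^{-\theta_1}$. If there is no such $n$, the claim follows from
$|u|\le1$.
\end{proof}

\section{Cutoff functions and lower bounds}\label{s3}

Let $\delta_r(x)=(r^{w_1}x_1,\dots,r^{w_d}x_d)$, with integers $w_i\ge1$. Let
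$D_1$ be a bounded connected open neighborhood of $0$, put $D_r=\delta_rD_1$, and
assume that $D_r\Subset D_{r'}$ for $r<r'$. Set $U=D_4$. We consider second order
operators $L_\tau$, $\tau>0$, with the following property. On each bounded
open subset of $\C^d$ their coefficients are holomorphic for small $\tau$, and
converge uniformly as $\tau\to0$ to those of $L_0=\sum\widehat X_j^2$. Here the
$\widehat X_j$ are real polynomial vector fields satisfying the bracket condition
on $\R^d$. We call $f\in C^\infty(U)$ \emph{$\tau$-admissible} if $L_\tau f=0$
and $|f|\le1$.

For an integer $m\ge1$ and an open set $V\subset U$ define
\begin{gather*}
\|\psi\|_m=\max_{|\alpha|\le m}m^{-|\alpha|}\sup|\partial^\alpha\psi|,\\
\nu_m(f,V)=\sup\Big\{\Big|\int f\psi\Big|:\ \psi\in C_c^m(V),\ \|\psi\|_m\le1\Big\},
\qquad
[f]_V=\sup_{m\ge1}\frac{\nu_m(f,V)^{1/m}}m .
\end{gather*}
If $|f|\le1$, then $\nu_m(f,V)\le|U|$ and $[f]_V\le C$. Since
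$m^{-1}e^{-H/m}\le1/H$ for $H>0$, we also have
\begin{equation}\label{depth}
\sup_{D_1}|f|\le e^{-H}\quad\Longrightarrow\quad[f]_{D_1}\le C/H .
\end{equation}
The quantity $[f]$ satisfies a doubling inequality with a constant independent of
the solution.

\begin{prp}\label{dbl}
There are $C_0>1$ and $\tau_0>0$ such that $[f]_{D_2}\le C_0[f]_{D_1}$ for all
$\tau\le\tau_0$ and all $\tau$-admissible $f$.
\end{prp}

The proof uses three elementary facts and two lemmas. Constants may depend on
the sets involved, but not on $f$, $\tau$ or the order $m$.

(a) We have $\|\chi\psi\|_m\le2^m\|\chi\|_m\|\psi\|_m$. If $g$ is holomorphic in
a fixed complex neighborhood of the support of $\psi$, then Cauchy's inequalities
give $\|g\psi\|_m\le C^m\sup|g|\,\|\psi\|_m$.

(b) If $V'\Subset V$, there are $\chi_m\in C_c^\infty(V)$ with $0\le\chi_m\le1$,
$\chi_m=1$ near $\overline{V'}$, and $\|\partial^\beta\chi_m\|_m\le C^m$ for
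$|\beta|\le2$. These are the usual cutoffs obtained by $m+2$ convolutions at a
scale proportional to $1/m$; see \cite[Theorem 1.4.2]{H2}. Taking products, we
get finite partitions of unity with the same bounds.

(c) If $\psi\in C_c^m(U)$ and $\lambda\ge1$, there is an entire function $g$ with
\[
\|\psi-g\|_{L^2(\R^d)}\le(Cm/\lambda)^m\|\psi\|_m,\qquad
\sup_{|\IM z|\le1}|g(z)|\le C^\lambda\|\psi\|_m .
\]
Indeed, restrict the Fourier transform of $\psi$ to $|\xi|\le\lambda$ and use
Plancherel's formula.

\begin{lem}\label{loc}
Let $|f|\le1$ on $U$.

{\rm(i)} If $V'\Subset V_1\cup\dots\cup V_n$, then $[f]_{V'}\le C\max_j[f]_{V_j}$.

{\rm(ii)} If $V'\Subset V$, there are $\eps_0,C>0$ with the following property. If
$\nu_M(f,V)\le\eps_0^M$ for some integer $M\ge1$, then $[f]_{V'}\le C/M$.
\end{lem}

\begin{proof}
By (a) and (b), $\nu_m(f,V')\le C^m\max_j\nu_m(f,V_j)$. This proves (i).

For (ii) we must show that $\nu_m(f,V')\le(Cm/M)^m$ for all $m$. This is clear if
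$m\ge M$. Let $m<M$ and $\psi\in C_c^m(V')$ with $\|\psi\|_m\le1$. Take $g$ from
(c) with $\lambda=M$, and write $\psi=\chi_Mg+\chi_M(\psi-g)$. Then
\[
\Big|\int f\psi\Big|\le C_1^M\nu_M(f,V)+(Cm/M)^m .
\]
With $\eps_0=1/(eC_1)$, the first term is at most $e^{-M}\le(m/M)^m$.
\end{proof}

Let $F$ be relatively closed in $U$ and $x_0\in F$. We say that $x_0-y_0$ is a
\emph{normal} to $F$ at $x_0$ if some open Euclidean ball with center $y_0$ is
contained in $U\setminus F$ and has $x_0$ on its boundary.

\begin{lem}\label{hol}
Let $\xi$ be a normal to $F$ at $x_0$, with $\widehat X_j(x_0)\cdot\xi\ne0$ for
some $j$. Then there are a neighborhood $V'$ of $x_0$, an open set
$V\Subset U\setminus F$ and $C>0$ such that $[f]_{V'}\le C[f]_V$ for all
sufficiently small $\tau$ and all $\tau$-admissible $f$.
\end{lem}

\begin{proof}
Passing to a smaller tangent ball, we may assume that the closed ball
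$\{|x-y_0|\le R\}$ lies in $U$ and meets $F$ only at $x_0$. For $\eta>0$ let $h$
be the polynomial $h(x)=R^2+\eta-|x-y_0|^2$. For small $\eta$ and $\tau$, the
surface $h=0$ is uniformly noncharacteristic near $x_0$ for the transpose
$L_\tau^*$.

The linear Cauchy--Kovalevskaya theorem \cite[Section 9.4]{H2} gives a complex
ball $\mathcal U$ centered at $x_0$, with $\mathcal U\cap\R^d\Subset U$, and a
constant $C$, both independent of small $\eta$ and $\tau$, with the following
property. For every entire $G$ there is a holomorphic function $\Phi$ on
$\mathcal U$ such that
\begin{equation}\label{CK}
L_\tau^*\Phi=G,\qquad\Phi=d\Phi=0\ \text{ on }\{h=0\},\qquad
\sup_{\mathcal U}|\Phi|\le C\sup_{|z-x_0|\le1}|G(z)| .
\end{equation}
We take $\mathcal U$ so small that $h=0$ is noncharacteristic throughout it.

Choose real balls $O'\Subset O\Subset\mathcal U\cap\R^d$ centered at $x_0$. Fix
$\eta$ so small that $F\cap\{h\ge0\}\subset O'$. The compact set
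$(\overline O\setminus O')\cap\{h\ge0\}$ is then disjoint from $F$, and we let
$V\Subset U\setminus F$ be a neighborhood of it. Choose neighborhoods
$V'\Subset V''\Subset O'\cap\{h>0\}$ of $x_0$. Let $\chi_M$ be the cutoffs of (b)
for the pair $O'\Subset O$.

Let $\psi\in C_c^M(V'')$ with $\|\psi\|_M\le1$. By (a), $\|h^{-M}\psi\|_M\le C^M$.
Apply (c) to $h^{-M}\psi$ with $\lambda=TM$, where $T\ge1$, and call $g$ the
resulting entire function. Writing $h_+=\max(h,0)$, we have
\[
\|\psi-\chi_Mh_+^Mg\|_{L^1}=\|\chi_Mh_+^M(h^{-M}\psi-g)\|_{L^1}\le(C/T)^M ,
\]
with $C$ independent of $T$. Let $\Phi$ solve \eqref{CK} with $G=h^Mg$. It
vanishes to order $M+2$ on $h=0$, so $\Phi_+=\mathbf 1_{\{h>0\}}\Phi$ is of class
$C^{M+1}$ on $O$. Moreover
\[
L_\tau^*(\chi_M\Phi_+)=\chi_Mh_+^Mg+\psi',\qquad\psi'=[L_\tau^*,\chi_M]\Phi_+ .
\]
The commutator term $\psi'$ belongs to $C_c^M(V)$. By \eqref{CK}, Cauchy's
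inequalities and (b), it satisfies $\|\psi'\|_M\le C_T^M$. Since
$\int fL_\tau^*(\chi_M\Phi_+)=0$, we conclude that
\[
\nu_M(f,V'')\le(C/T)^M+C_T^M\nu_M(f,V)\le(C/T)^M+\big(C_TM[f]_V\big)^M .
\]

Let $\eps_0$ be the constant of Lemma \ref{loc}(ii) for $V'\Subset V''$, and fix
$T$ with $C/T\le\eps_0/2$. That lemma gives $[f]_{V'}\le C/M$ for every integer
$M\ge1$ such that $C_TM[f]_V\le\eps_0/2$. Take the largest such $M$, or let
$M\to\infty$ if $[f]_V=0$. If there is no such $M$, then $[f]_V>\eps_0/(2C_T)$
and we use $[f]_{V'}\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dbl}]
Call $x\in U$ good if it has a neighborhood $V$ such that, for some $C$, the
inequality $[f]_V\le C[f]_{D_1}$ holds for all sufficiently small $\tau$ and all
$\tau$-admissible $f$. The set $F$ of the remaining points is relatively closed
and does not meet $D_1$. By Lemma \ref{loc}(i), an inequality of the same form
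holds for every open $V\Subset U\setminus F$. Hence, by Lemma \ref{hol}, every
normal to $F$ is orthogonal to all the $\widehat X_j$.

By \cite[Th\'eor\`eme 2.1]{Bo}, if a smooth vector field is orthogonal to all
normals to $F$, then its integral curves in $U$ which meet $F$ stay in $F$. By the
Chow--Rashevskii theorem, any two points of $U$ are joined in $U$ by a chain of
integral curves of the $\pm\widehat X_j$. Thus $F$ is empty, and we may take
$V=D_2$.
\end{proof}

Suppose now that $f_\tau=u\circ\delta_\tau$ is $\tau$-admissible for all
$\tau\le\tau_0$. The map $\psi\mapsto\psi\circ\delta_{1/2}$ does not increase
$\|\psi\|_m$, so a change of variables gives
$[f_{2\tau}]_{D_1}\le[f_\tau]_{D_2}$. Iterating Proposition \ref{dbl}, we find
\[
[f_{\tau_0}]_{D_2}\le C_0^{j+1}[f_\tau]_{D_1},\qquad\tau=2^{-j}\tau_0 .
\]
Put $A_0=\log_2C_0$. If $[f_{\tau_0}]_{D_2}>0$, then \eqref{depth} yields
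\begin{equation}\label{low}
\sup_{D_r}|u|\ge\exp\Big(-\frac{C\,r^{-A_0}}{[f_{\tau_0}]_{D_2}}\Big),
\qquad0<r\le\tau_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}(i)]
Take $D_r=B_r$ and $L_\tau=\Delta_\G$ for all $\tau$, so that we may take
$\tau_0=1$. We may assume that $N$ is an integer. Let $\chi_N$ be the cutoff of
(b) for $B_{3/2}\Subset B_2$, and use $\psi=\chi_N\bar u$ as a test function. The
Gevrey bound \eqref{iso} and the estimate \eqref{sub} give
\[
\|\psi\|_N\le C^NN^{(k-1)N},\qquad\int u\psi\ge\int_{B_{3/2}}|u|^2\ge c\,e^{-2N}.
\]
Hence $[u]_{B_2}\ge cN^{-k}$, and \eqref{low} gives the result with $A=A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We use privileged coordinates at $p$, see \cite{Be}. These are obtained by a
polynomial change of variables sending $p$ to $0$. In them there are dilations
$\delta_r$ such that the Taylor series of each $X_j$ is a field $\widehat X_j$,
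homogeneous of degree $-1$, plus terms of higher degree. The $\widehat X_j$ satisfy
the bracket condition on $\R^d$.

By analyticity, $X_j^\tau=\tau\,\delta_\tau^*X_j$ converges to $\widehat X_j$
uniformly on bounded subsets of $\C^d$. So the operators
\[
L_\tau=\sum_j(X_j^\tau)^2+\tau\sum_j(c_j\circ\delta_\tau)X_j^\tau
+\tau^2c_0\circ\delta_\tau
\]
are of the type considered above. Let $D_1=(-1,1)^d$. After decreasing $\tau_0$
and multiplying $u$ by a constant, $u\circ\delta_\tau$ is $\tau$-admissible for
$\tau\le\tau_0$. By Bony's uniqueness theorem,$[u\circ\delta_{\tau_0}]_{D_2}>0$. Since $D_r\subset\{|x|\le Cr\}$ for $r\le1$,
the estimate \eqref{low} proves the theorem with $A=A_0+1$.
\end{proof}

\section{A moment problem in two variables}\label{s4}

Let $\Sigma=\{(\rho,b):\rho\in\R\setminus\{0\},\ b>0\}$, and on $\Sigma$ put
\[
\kappa(\rho,b)=\Big(\frac{b^2}{16\rho^6}+\frac{9\rho^6}{b}\Big)^{1/2}.
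\]
If $\kappa_1=b/(4|\rho|^3)$ and $\kappa_2=3|\rho|^3/\sqrt b$, then
$\kappa_1\kappa_2^2=9|\rho|^3/4$ and $\kappa_1\kappa_2=3\sqrt b/4$. It follows
that
\begin{equation}\label{kap}
\max(|\rho|,b^{1/4})\le\kappa,\qquad\kappa(r\rho,r^4b)=r\kappa(\rho,b)\quad(r>0).
\end{equation}
Denote by $\cP$ the linear span of the monomials $\rho^jb^l$ with $j,l\ge0$ and
$j\not\equiv2\pmod3$.

\begin{prp}\label{mom}
Let $1<\gamma<3/2$. There is a nonzero complex measure $\mu$ on $\Sigma$ such that
\[
\int_\Sigma e^{\kappa^\gamma/2}\,d|\mu|<\infty,\qquad
\int_\Sigma F\,d\mu=0\quad\text{for all }F\in\cP .
\]
\end{prp}

As in the classical treatment of weighted polynomial approximation (see
\cite[Chapter VI]{Ko}), we deduce this from the boundedness of a point evaluation.
Two lemmas are needed. Fix $\gamma'\in(\gamma,3/2)$ and put
$g(s)=s^{\gamma'}+s^{-1}$.

\begin{lem}\label{PL}
There is a constant $C$ such that the following holds for all $T\ge1$.

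{\rm(i)} If $F(\rho)$ is a polynomial without monomials $\rho^j$,
$j\equiv2\pmod3$, then
\[
\max_{\rho\in\C,\,|\rho|\le1}|F(\rho)|
\le e^{CT}\sup_{\rho\in\R\setminus\{0\}}|F(\rho)|\,e^{-Tg(|\rho|)} .
\]

{\rm(ii)} If $f(b)$ is any polynomial, then
\[
\max_{b\in\C,\,|b|\le1}|f(b)|\le e^{CT}\sup_{b>0}|f(b)|\,e^{-Tg(b^{1/3})} .
\]
\end{lem}

\begin{proof}
In each case let $M$ be the supremum on the right. In the sector
$S=\{|\arg\sigma|<\pi/3\}$ we have $\RE g(\sigma)\ge c\,g(|\sigma|)$, with
$c=\cos(\pi\gamma'/3)>0$. So $h=\exp(-2Tg/c)$ is holomorphic in $S$ and satisfies
$|h(\sigma)|\le e^{-2Tg(|\sigma|)}$, while $|h(\sigma)|\ge e^{-CT}$ for
$|\sigma|=2$.

(i) Let $\omega=e^{i\pi/3}$ and $F_\pm(\sigma)=\omega^{\mp1}F(\omega^{\mp1}\sigma)$.
For $j\not\equiv2\pmod 3$ we have $\omega^{j+1}+\omega^{-j-1}=(-1)^j$. Therefore
\begin{equation}\label{three}
F_+(\sigma)+F_-(\sigma)=F(-\sigma).
\end{equation}
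Let $S_\pm=\{0<\pm\arg\sigma<\pi/3\}$. For $\sigma_0\in S_+$, Cauchy's formula gives
\[
2\pi i\,F_+(\sigma_0)h(\sigma_0)
=\int_{\partial S_+}\frac{F_+h}{\sigma-\sigma_0}\,d\sigma
-\int_{\partial S_-}\frac{F_-h}{\sigma-\sigma_0}\,d\sigma .
\]
On the ray $\arg\sigma=\pm\pi/3$ we have $|F_\pm(\sigma)|=|F(|\sigma|)|$. On the
positive axis the two integrals combine into one containing $F_++F_-=F(-\sigma)$.
So only values of $F$ at real points occur. For $|\sigma_0|=2$, the distance from
$\sigma_0$ to the three rays is at least $c|\sigma_0^6-64|$. With
$\rho=\omega^{-1}\sigma_0$ we obtain
\begin{equation}\label{arc}
|(\rho^6-64)F(\rho)|\le e^{CT}M
\end{equation}
for $|\rho|=2$ and $-\pi/3<\arg\rho<0$.

The polynomials $\overline{F(\bar\rho)}$ and $F(-\rho)$ satisfy the same
hypothesis with the same $M$. Hence \eqref{arc} holds on the arcs
$|\arg(\pm\rho)|<\pi/3$ of the circle $|\rho|=2$. If $\rho$ is interior to one of
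the two remaining arcs, then $-\omega\rho$ and $-\omega^{-1}\rho$ lie on the arcs
already treated. So \eqref{three}, with $\sigma=-\rho$, extends \eqref{arc} to the
whole circle. The maximum principle gives (i).

(ii) On $\partial S$ we have $-\sigma^3=|\sigma|^3$. Cauchy's formula in $S$ for
$f(-\sigma^3)h(\sigma)$ gives, in the same way, $|(b-8)f(b)|\le e^{CT}M$ for
$|b|=8$. We conclude again by the maximum principle.
\end{proof}

Near the axes, $\kappa^\gamma$ is much larger than the weights of Lemma \ref{PL}.
We overcome this by using that lemma at all scales and absorbing an error in the
exponent.

\begin{lem}\label{eval}
Let $\Psi=\kappa^\gamma+|\rho|^{-1}+b^{-1}$. There is a constant $C$ such that
\[
|F(0,0)|\le C\sup_\Sigma|F|e^{-\Psi}\qquad\text{for all }F\in\cP .
\]
\end{lem}

\begin{proof}
Put $K_r=\{(\rho,b)\in\C^2:|\rho|\le r,\ |b|\le r^4\}$ and
$W=g(|\rho|)+g(b^{1/3})$. Apply Lemma \ref{PL}(ii) for fixed complex $\rho$, and
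then Lemma \ref{PL}(i) for fixed $b>0$. This gives
\begin{equation}\label{two}
\max_{K_1}|F|\le e^{C_1T}\sup_\Sigma|F|e^{-TW},\qquad F\in\cP,\ T\ge1 .
\end{equation}
Let $H=\max(1,|\rho|,b^{1/4})^\gamma$. Since $\gamma'>\gamma$, the quotient $W/H$
tends to infinity when $(\rho,b)$ leaves the compact subsets of $\Sigma$. So
$E=\{W\le2C_1H\}$ is a compact subset of $\Sigma$, and $\Psi\le C_2$ on $E$ for
some $C_2>0$.

Let $F\in\cP$ satisfy $|F|\le e^\Psi$ on $\Sigma$. As $F$ is a polynomial, the
number
\[
Q=\sup_{r\ge1}r^{-\gamma}\log^+\max_{K_r}|F|
\]
is finite. For $r\ge1$ let $F_r(\rho,b)=F(r\rho,r^4b)$, which belongs to $\cP$. By
\eqref{kap} and the definition of $Q$,
\[
\log|F_r|\le r^\gamma\min(\Psi,QH)\qquad\text{on }\Sigma .
\]
Take $T=(1+Q/(2C_1))r^\gamma$. Outside $E$ we have $TW\ge r^\gamma QH$, so
$|F_r|e^{-TW}\le1$ there. On $E$ we have $|F_r|\le e^{C_2r^\gamma}$. Thus
\eqref{two}, applied to $F_r$, gives
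\[
\log\max_{K_r}|F|\le(C_1+Q/2+C_2)\,r^\gamma,\qquad r\ge1 .
\]
Hence $Q\le2(C_1+C_2)$, and $|F(0,0)|\le e^{2(C_1+C_2)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
By \eqref{kap}, $Fe^{-\Psi}$ belongs to $C_0(\Sigma)$, the space of continuous
functions vanishing at infinity, for every $F\in\cP$. Lemma \ref{eval}, together
with the Hahn--Banach and Riesz theorems, gives a measure $\mu_0$ on $\Sigma$ with
\[
\int e^\Psi\,d|\mu_0|<\infty,\qquad\int F\,d\mu_0=F(0,0)\quad(F\in\cP).
\]
Taking $F=1$ shows that $\mu_0\ne0$. Since $b\cP\subset\cP$ and $0<b\le\kappa^4$,
the measure $\mu=b\,\mu_0$ has the required properties.
\end{proof}

\section{Flat harmonic functions in step three}\label{s5}

We first construct a family of harmonic functions on $\J$ indexed by $\Sigma$. Let
$\Ai$ be the Airy function and put
\[
\varphi(x)=\Ai'(x^2)-x\Ai(x^2).
\]
This is a Schwartz function on $\R$, and an entire function with
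$|\varphi(x)|\le Ce^{C|x|^3}$. From $\Ai''(s)=s\Ai(s)$ we get
$\varphi'=-2x^2\varphi-\Ai(x^2)$, and then
\begin{equation}\label{ode}
\varphi''=(4x^4-6x)\varphi .
\end{equation}
Both $\varphi(0)=\Ai'(0)$ and $\varphi'(0)=-\Ai(0)$ are nonzero. The Taylor
coefficients of $\varphi$ satisfy
$(j+2)(j+1)\varphi_{j+2}=4\varphi_{j-4}-6\varphi_{j-1}$, where $\varphi_j=0$ for
$j<0$. Hence
\begin{equation}\label{gap}
\varphi_j=0\qquad\text{for }j\equiv2\pmod3 .
\end{equation}

For $(\rho,b)\in\Sigma$ define vectors in $\C^3$ by
\[
\lambda=(2\rho^3,0,0),\qquad\beta=(0,\sqrt b,0),\qquad
\zeta=\Big(-\frac b{4\rho^3},\,-\frac{3\rho^3}{\sqrt b},\,i\kappa\Big).
\]
For the bilinear scalar product of $\C^3$ we have
\begin{equation}\label{gram}
\begin{gathered}
\lambda\cdot\lambda=4\rho^6,\qquad\lambda\cdot\beta=0,\qquad\beta\cdot\beta=b,\\
\lambda\cdot\zeta=-b/2,\qquad\beta\cdot\zeta=-3\rho^3,\qquad\zeta\cdot\zeta=0 .
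\end{gathered}
\end{equation}
With $dR$ the normalized Haar measure of $O(3)$, set
\[
U_{\rho,b}(x,y,z,t)=\varphi(\rho x)\int_{O(3)}
e^{i(R\zeta\cdot y+R\beta\cdot z+R\lambda\cdot t)}\,dR .
\]

\begin{lem}\label{U}
The functions $U_{\rho,b}$ have the following properties.

{\rm(i)} $\Delta_\J U_{\rho,b}=0$.

{\rm(ii)} For every multi-index $\alpha$, the function
$(\rho,b)\mapsto\partial^\alpha U_{\rho,b}(0)$ belongs to $\cP$.

{\rm(iii)} For $p$ in a compact subset of $\J$ and $s\in\C$,
\[
|\partial^\alpha U_{\rho,b}(p)|\le C_\alpha e^{C\kappa},\qquad
|U_{\rho,b}(\delta_sp)|\le Ce^{C|s|^3\kappa^3},
\]
with constants independent of $(\rho,b)$.
\end{lem}

\begin{proof}
By \eqref{gram}, the scalar square of $R(\zeta+x\beta+x^2\lambda)$ is
$4\rho^6x^4-6\rho^3x$. So \eqref{LJ} and \eqref{ode} show that $\varphi(\rho x)$
times each exponential is harmonic. This proves (i).

A derivative of the integral at $y=z=t=0$ is a polynomial in
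$(\zeta,\beta,\lambda)$ which is invariant under the diagonal action of $O(3)$. By
the first fundamental theorem of invariant theory \cite[Chapter II]{We}, it is a
polynomial in the six scalar products. By \eqref{gram} it is thus a polynomial in
$\rho^3$ and $b$. Together with \eqref{gap} this proves (ii).

Finally, \eqref{kap} gives $|\rho|\le\kappa$, $|\zeta|=\sqrt2\kappa$,
$|\beta|\le\kappa^2$ and $|\lambda|\le2\kappa^3$. The first bound in (iii) follows
because $\beta,\lambda$ are real and all derivatives of $\varphi$ are bounded on
$\R$. The second follows from the growth of $\varphi$ in $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose $\gamma\in(1,3/2)$ with $3\gamma/(3-\gamma)>a$. Take $\mu$ from Proposition
\ref{mom} and define
\[
u=\int_\Sigma U_{\rho,b}\,d\mu(\rho,b).
\]
By Lemma \ref{U}(iii) we may differentiate under the integral sign. So $u$ is
smooth and harmonic on $\J$. By Lemma \ref{U}(ii) it is flat at $0$.

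\smallskip
{\bf Step 1.} We show that $u\not\equiv0$. For fixed $x$, the function
$(z,t)\mapsto u(x,0,z,t)$ is the Fourier transform of a finite measure on $\R^6$,
namely the image of $\varphi(\rho x)\,d\mu\,dR$ under
$(\rho,b,R)\mapsto(R\beta,R\lambda)$. If $u\equiv0$, this measure is zero. Since
$|R\beta|^2=b$ and $|R\lambda|=2|\rho|^3$, it follows that
\[
\int H(|\rho|,b)\,\varphi(\rho x)\,d\mu=0
\]
for all $x\in\R$ and all $H\in C_c((0,\infty)^2)$. Evaluate this identity and its
$x$-derivative at $x=0$. As $\varphi(0)\varphi'(0)\ne0$, we see that $\mu$
annihilates all functions $H_1(|\rho|,b)+\rho H_2(|\rho|,b)$. Every element of
$C_c(\Sigma)$ has this form. So $\mu=0$, a contradiction.

\smallskip
{\bf Step 2.} We estimate the decay. Let $p\in B_1$, $0<r\le1$ and $n\ge1$. Write
$U_{\rho,b}(\delta_sp)=\sum_jf_js^j$, and let
$\mathcal R=\sum_{j\ge n}f_jr^j$. Each $f_j$ belongs to $\cP$, so
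$u(\delta_rp)=\int\mathcal R\,d\mu$. Lemma \ref{U}(iii) and Cauchy's inequalities
on the circle $|s|=n^{1/3}/\kappa$ give
\[
|f_j|\le e^{C_3n}(\kappa n^{-1/3})^j .
\]
Put $\eps=e^{-C_3-1}$ and $K=\eps n^{1/3}/r$, so that
$|f_j|r^j\le e^{C_3n}(\eps\kappa/K)^j$.

If $\kappa\le K$, then $|\mathcal R|\le2e^{-n}$. If $\kappa>K$, we bound the whole
series and its first $n$ terms separately:
\[
|\mathcal R|\le Ce^{C\kappa}+2e^{C_3n}(\kappa/K)^n
\le Ce^{C\kappa}+2\exp\big((C_3+1)\,n\,(\kappa/K)^\gamma\big).
\]
Suppose that $K^\gamma\ge4(C_3+1)n$. Then for $\kappa>K$ we have
$|\mathcal R|\le Ce^{\kappa^\gamma/4}\le Ce^{-n}e^{\kappa^\gamma/2}$. Integration
against $|\mu|$ gives $|u(\delta_rp)|\le Ce^{-n}$. The condition on $K$ reads
$n\le c\,r^{-3\gamma/(3-\gamma)}$, and therefore
\[
\sup_{B_r}|u|\le C\exp\big(-c\,r^{-3\gamma/(3-\gamma)}\big)\le C'\exp(-r^{-a}).
\]
One of the functions $\RE u$, $\IM u$ is nonzero, and it satisfies all the
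assertions of the theorem.
\end{proof}

\begin{rmk}\label{sharp}
The separated solutions show that $N^3$ cannot be replaced by a smaller power in
Theorem \ref{th2}(i) for $\G=\J$. Take $b=\rho^4$ with $\rho$ large, so that
$\kappa$ is a constant multiple of $\rho$. Compose
$\varphi(\rho x)e^{i(\zeta\cdot y+\beta\cdot z+\lambda\cdot t)}$ with the left
translation by $(-\frac12,0,0,0)$. The result is a harmonic function of modulus
$|\varphi(\rho(x-\frac12))|e^{-\kappa y_3}$. Its supremum is at most $e^{C\rho}$ on
$B_4$, at least $|\varphi(0)|$ on $B_1$, and at most $e^{-c\rho^3}$ on $B_{1/4}$.
\end{rmk}

\end{document}
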